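\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathfrak M}
\newcommand{\LL}{\mathfrak L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\tS}{\widetilde S}
\newcommand{\Haff}{H^{\mathrm{aff}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}

\title[Young wall construction of affine pavings]{Young wall construction of affine pavings of Kleinian Hilbert schemes and $ADE$ quiver varieties}
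\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite subgroup $\Gamma$ of $SL_2(\C)$, we pave the Hilbert scheme of $\Gamma$-stable finite subschemes of $\C^2$ by affine spaces. We deduce that all Nakajima quiver varieties of finite type $ADE$, their Lagrangian subvarieties and their graded versions have affine pavings. The cells are obtained by attaching a Young wall to an ideal. Outside type $E_8^{(1)}$, the affine energy function gives the codimension of a cell in the punctual Hilbert scheme, and the reduced Young walls label its irreducible components.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In \cite{Kang03}, Kang introduced \textit{Young walls} as a model for Kashiwara's crystals \cite{Kas91} of level-$1$ highest weight modules in classical affine types. The columns of a wall come from a \textit{perfect crystal} \cite{KMN}. In \cite{FHKS}, Fan, Han, Kang and Shin built such models for $D_4^{(3)}$ and $G_2^{(1)}$, and singled out the \textit{reduced} walls by the vanishing of the \textit{affine energy function} on adjacent columns. In \cite{Lau}, Laurie treated $E_6^{(1)}$, $E_7^{(1)}$ and $E_8^{(1)}$, including the crystals of the Fock spaces of \cite{KMPY}. Walls of higher level are studied in \cite{FHKK}. In these works the blocks are designed to reproduce a known crystal graph, and one would like to know which objects the walls describe.

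In types $A$ and $D$ there is a geometric answer. Let $\Gamma\subset SL_2(\C)$ be the corresponding finite group. The Hilbert scheme of $\Gamma$-stable ideals of $\C[x,y]$ is a union of Nakajima quiver varieties \cite{Nak94,Nak98}. In type $A$ it has cells labeled by Young diagrams, as in the work of Ellingsrud and Str\o mme \cite{ES}. In type $D$, Savage \cite{Sav} related Young walls to the components of the Lagrangian subvarieties, and Gyenge, N\'emethi and Szendr\H oi \cite{GNS} decomposed the Hilbert scheme into affine spaces labeled by Young walls. For quiver varieties of finite type and their graded versions, Nakajima \cite{Nak01a} proved that the homology is algebraic and torsion-free. This is the substitute for a paving that De Concini, Lusztig and Procesi \cite{DLP} used for Springer fibers. To our knowledge, the existence of affine pavings in type $E$ has remained open, both for the Hilbert schemes and for the quiver varieties of finite type.

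In this paper we solve both problems. We pave the Hilbert scheme for every $\Gamma$ (Theorem \ref{thm:hilb}), and we pave all quiver varieties of finite type, together with their Lagrangian subvarieties and torus fixed loci (Theorem \ref{thm:quiver}). The fixed loci include the graded quiver varieties, whose homology groups form the standard modules of simply-laced quantum affine algebras \cite{Nak01a}. Outside type $E_8^{(1)}$ we also find the geometric meaning of the condition used in \cite{FHKS}: the total affine energy of a wall is minus the codimension of its cell (Theorem \ref{thm:cells}).

Our construction starts from the equation $f$ of a smallest $\Gamma$-orbit of lines. A \textit{Young column} is a homogeneous $\Gamma$-stable fractional ideal of the curve $f=0$, and the wall of an ideal $J$ lists the restrictions of the ideals $(J:f^k)$ to this curve. The obstruction to placing two columns side by side lies in a one-dimensional space, and it vanishes exactly when the second column, suitably normalized, is not contained in the first. For $f=y$ this is the stratification of Brian\c con \cite{Bri} and Iarrobino \cite{Iar}. In type $A$, Kang and Park \cite{KP} read paths from kernels of powers in a similar way. The use of a one-dimensional obstruction space follows Cerulli Irelli, Esposito, Franzen and Reineke \cite{CEFR}.

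In type $E_8^{(1)}$ some columns move in a projective line, and the strata are no longer affine spaces. We repair this by merging strata, using a rule that resembles Franklin's involution on partitions. Finally, we find the torus fixed loci of the fundamental quiver varieties of finite type among the connected components of the graded Hilbert scheme.

Section \ref{sec:pre} collects the facts we need on pavings and quiver varieties. In Section \ref{sec:wall}, we attach a Young wall to an ideal and treat all types except $E_8^{(1)}$. Section \ref{sec:E8} deals with $E_8^{(1)}$. In Section \ref{sec:main}, we prove the main theorems.

\section{Affine pavings and quiver varieties}\label{sec:pre}

The following notation is used throughout.
\begin{itemize}
\item[--] $\Gamma$: a nontrivial finite subgroup of $SL_2(\C)$.
\item[--] $S=\C[x,y]$, graded by degree, and $\mm=(x,y)$.
\item[--] $\rho_i$ $(i\in I)$: the irreducible representations of $\Gamma$, with $\rho_0$ trivial.
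\item[--] $S_1\otimes\rho_i=\bigoplus_{j\sim i}\rho_j$: the McKay graph. It is an affine Dynkin diagram, called the \textit{type} of $\Gamma$.
\item[--] $\alpha_i$, $h_i$, $\Lambda_i$: its simple roots, simple coroots and fundamental weights.
\item[--] $(\ ,\ )$: the form on $\Z^I$ given by its Cartan matrix.
\end{itemize}

A \textit{module} is an $S$-module with a compatible action of $\Gamma$. Submodules and ideals are always $\Gamma$-stable. An ideal is \textit{punctual} if it contains a power of $\mm$. The \textit{content} of a finite-dimensional module is the vector of multiplicities of the $\rho_i$.

For a graded module $M$, put $M_{i,d}=\Hom_\Gamma(\rho_i,M_d)$. We call $(i,d)$ a \textit{position} and $(\dim M_{i,d})$ the \textit{dimension vector}. Multiplication by $S_1$ amounts to linear maps $M_{i,d}\to M_{j,d+1}$ for $j\sim i$, called \textit{arrows}. A graded submodule is a collection of subspaces preserved by the arrows. The Koszul complex of $M$ is the sum of the complexes
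\begin{equation}\label{eq:koszul}
M_{i,d-2}\longrightarrow\bigoplus_{j\sim i}M_{j,d-1}\longrightarrow M_{i,d},
\end{equation}
whose components are nonzero multiples of arrows. Let $\mu_{i,d}(M)$ be the Euler characteristic of \eqref{eq:koszul}.

We write $\hom$ and $\ext^1$ for the $\Gamma$-invariants of degree $0$ in $\Hom_S$ and $\Ext^1_S$, and $\chi=\dim\hom-\dim\ext^1$. A finitely generated graded module $M$ with zero socle has a free resolution of length at most one. For such $M$, the number $\chi(M,Z)$ is additive in both variables whenever it is defined, and
\begin{equation}\label{eq:euler}
\chi(M,Z)=\sum_{i,d}\mu_{i,d}(M)\dim Z_{i,d}
\end{equation}
if the components of $Z$ are finite-dimensional.

\begin{defn}
A finite partition of a variety is \textit{filtrable} if its parts can be ordered so that the union of the first $n$ parts is closed for every $n$. An \textit{affine paving} is a filtrable partition whose parts are isomorphic to affine spaces. An \textit{affine bundle} is a torsor under a vector bundle.
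\end{defn}

All varieties carry the reduced structure. By the Quillen--Suslin theorem, an affine bundle over an affine space is an affine space.

\begin{Prop}\label{prop:BB}
Let $\C^*$ act on a smooth quasi-projective variety $Z$ with projective fixed locus, and assume that $\lim_{s\to0}sz$ exists for all $z$. If the fixed locus has an affine paving, then so do $Z$ and the subvariety where $\lim_{s\to\infty}sz$ exists.
\end{Prop}

\begin{proof}
Apply \cite{BB73,BB76} to a smooth projective equivariant compactification. The attracting (resp.\ repelling) sets of the fixed components of $Z$ form a filtrable partition of the variety in question. Each is a locally trivial fibration whose fiber is a representation with weights of one sign. Over a cell $A$, such a fibration is the spectrum of a positively graded $\C[A]$-algebra which is locally a polynomial ring. Splitting off the projective module of indecomposables identifies it with a vector bundle on $A$.
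\end{proof}

For $v,w\in\Z_{\ge0}^I$, let $\pi:\MM(v,w)\to\MM_0(v,w)$ be the quiver variety of the McKay graph, where stable means generated by the framing. Put $\LL(v,w)=\pi^{-1}(0)$ and identify $w$ with $\sum w_i\Lambda_i$. The quiver varieties of \textit{finite type} are those with $v_0=w_0=0$. The torus $T=T_w\times\C^*$ acts, where $T_w$ is a maximal torus of $\prod GL(w_i)$.

\begin{Thm}[{\cite{Nak94,Nak98,Nak99,Nak01a,Nak01b}}]\label{thm:nak}\
\begin{enumerate}
\item The variety $\MM(v,w)$ is nonempty if and only if $w-\sum v_i\alpha_i$ is a weight of the irreducible module of highest weight $w$. It is then smooth of dimension $2v\cdot w-(v,v)$, and $\LL(v,w)$ is of pure half dimension. The map $\pi$ is projective, and $\C^*$ contracts $\MM_0(v,w)$ to $0$.
\item The variety $\MM(v,\Lambda_0)$ parametrizes the ideals $J$ such that $S/J$ has content $v$, and $\LL(v,\Lambda_0)$ parametrizes the punctual ones.
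\item The fixed locus $\MM(v,w)^T$ is a disjoint union of products of varieties $\MM(v',\Lambda_i)^{\C^*}$ with $w_i>0$ and $v'\le v$.
\item The fixed locus $\MM(v,\Lambda_i)^{\C^*}$ is the disjoint union of the varieties $\HH_i(V)$ of graded quotients of $S\otimes\rho_i$ with dimension vector $V$ of content $v$. A nonempty $\HH_i(V)$ is smooth and projective of pure dimension
\[
\Delta(V,W)=\sum_{j,d}V_{j,d}\Big(W_{j,d}+W_{j,d+2}-V_{j,d}-V_{j,d+2}+\sum_{l\sim j}V_{l,d+1}\Big),
\]
where $W_{j,d}=\delta_{j,i}\delta_{d,0}$.
\end{enumerate}
\end{Thm}

\section{Young wall model for Hilbert schemes}\label{sec:wall}

\subsection{Young columns}
Let $f$ be the reduced equation of a smallest $\Gamma$-orbit of lines through the origin, and put $e=\deg f$. By Klein's description of the invariants \cite{Kle}, there is a homogeneous invariant $g$ prime to $f$ with the following degree.
\[
\begin{array}{c|ccccc}
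\text{type}&A_{n-1}^{(1)}&D_{n+2}^{(1)}&E_6^{(1)}&E_7^{(1)}&E_8^{(1)}\\ \hline
|\Gamma|&n&4n&24&48&120\\
e&1&2&4&6&12\\
\deg g&n&2n&6&8&20
\end{array}
\]
The form $f$ spans a character $\rho_o$, which is trivial only in type $E_8^{(1)}$. Set
\[
\tS=S[g^{-1}],\qquad \OO=S/fS,\qquad K=\tS/f\tS .
\]
The ring $K\supset\OO$ is a product of $e$ Laurent polynomial rings, one for each line. Choose coordinates in which $x$ does not divide $f$, and put $t=f_y/x\in K$. This is a unit of degree $e-2$. By Euler's identity, $df=t\,(x\,dy-y\,dx)$ along the lines, so $t$ also spans $\rho_o$.

\begin{defn}
A \textit{Young column} is a nonzero finitely generated graded submodule $L$ of $K$.
\end{defn}

Since $\Gamma$ is transitive on the lines, $L$ contains $K_d$ for all large $d$. The usual picture of a column is obtained by stacking the composition factors of $K/L$ according to their degrees, a factor $\rho_i$ having color $i$.

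For $a\in K$, let $\tr a$ be the sum of the values of its component of degree $0$ on the $e$ lines. The form $\tr(ab/t)$ pairs $K_d$ perfectly with $K_{e-2-d}$. We write $\perp$ for orthogonal complements.

\begin{Lem}\label{lem:dual}
For graded submodules $M,M'$ of $K$, we have $M^\perp=\{a\in K\mid aM\subset\OO\}$, and
\[
1\in M'M^\perp\quad\Longleftrightarrow\quad tM'\not\subset M.
\]
\end{Lem}

\begin{proof}
Let $\lambda_1,\dots,\lambda_e$ be the slopes of the lines. For $a\in S_{e-2}$, Lagrange interpolation gives $\sum_k a(1,\lambda_k)/f_y(1,\lambda_k)=0$. Thus $\OO\subset\OO^\perp$, and equality holds because $\dim\OO_d+\dim\OO_{e-2-d}=e$. The first assertion follows.

Averaging over $\Gamma$ sends $a\in K_0$ to $(\tr a)/e$. Hence $1\in M'M^\perp$ if and only if $\tr(M'M^\perp)\ne0$, that is, if and only if $tM'\not\subset M^{\perp\perp}=M$.
\end{proof}

For a submodule $U\subset\tS$, let $\overline U$ be its image in $K$, and put $(U:f^k)=\{a\in\tS\mid f^ka\in U\}$.

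\begin{Prop}\label{prop:key}
Let $M$ be a Young column, and let $U'\subset\tS$ be a submodule such that $M'=\overline{U'}$ is graded.
\begin{enumerate}
\item There is a submodule $U\subset\tS$ with $(U:f)=U'$ and $\overline U=M$ if and only if $tM'\not\subset M$. These submodules then form a torsor under $\Hom_S(M,f\tS/fU')^\Gamma$.
\item If $tM'\not\subset M$ and $U'$ is graded, then the graded $U$ form a torsor under $\hom(M,f\tS/fU')$, and $\ext^1(M,f\tS/fU')=0$.
\item If $U'$ is a punctual ideal, then so is every $U$. In this case $f\tS$ may be replaced by $fS$ in the $\Hom$ spaces, and
\[
\Ext^1_S(M,fS/fU')\cong M^\perp/M'M^\perp .
\]
\end{enumerate}
\end{Prop}

\begin{proof}
Since $f$ annihilates $M$, the connecting maps are isomorphisms
\[
M^\perp=\Hom_S(M,\OO)\cong\Ext^1_S(M,fS),\qquad K=\Hom_S(M,K)\cong\Ext^1_S(M,f\tS).
\]
Since $M$ has projective dimension one, $\Ext^1_S(M,N)=\Ext^1_S(M,S)\otimes_SN$ for every $N$. This gives the formula in (3), and also
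\[
\Ext^1_S(M,f\tS/fU')\cong K/M'M^\perp .
\]
The submodules $U$ correspond to the equivariant lifts of the inclusion $M\to K$ to $\tS/fU'$. The obstruction to lifting is the class of $1$, and a lift can be averaged over $\Gamma$. So (1) follows from Lemma \ref{lem:dual}. The invariants of degree $0$ in $K$ are spanned by $1$, which gives (2). Finally, $fU'\subset U\subset U'$ and $\tS/S$ has no $f$-torsion, which gives the rest of (3).
\end{proof}

For a graded punctual ideal $U'$, the torsor in (2) has dimension
\begin{equation}\label{eq:fiber}
\chi(M,f\tS)-\chi(M,fU')=-1-\chi(M,fU').
\end{equation}
By \eqref{eq:euler}, this depends only on dimension vectors.

\subsection{Young walls}

\begin{defn}
A \textit{Young wall} is a sequence $Y=(L_0,L_1,\dots)$ of Young columns such that
\[
L_{k+1}\not\subset L_k\ \text{ for all }k,\qquad L_k=t^k\OO\ \text{ for }k\gg0.
\]
The wall $(t^k\OO)_{k\ge0}$ is the \textit{ground-state wall}. The \textit{columns} of a submodule $U\subset\tS$ are $L_k(U)=t^k\,\overline{(U:f^k)}$.
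\end{defn}

By Proposition \ref{prop:key}, the columns of a graded punctual ideal form a Young wall, and every Young wall arises in this way. The next lemma lets us work in families.

\begin{Lem}\label{lem:bundle}
Let $r\ge1$. Over a variety $A$, let $J_a$ be an algebraic family of punctual ideals. Let $z_a$ be an algebraic family of finitely generated graded submodules of $\tS/f^r\tS$, with constant dimension vector and containing all components of large degree. Let $\Upsilon$ be an affine subspace of $(\tS/f^r\tS)^\Gamma_0$ consisting of units. Consider the variety
\[
Z=\{(a,\upsilon,J)\mid \upsilon\in\Upsilon,\ (J:f^r)=J_a,\ J\bmod f^r=\upsilon z_a\},
\]
where $J$ runs over punctual ideals. If the fibers of $Z\to A$ are nonempty and of constant dimension, then $Z\to A$ is an affine bundle. The same holds if $J_a$ and $J$ are required to be graded.
\end{Lem}

\begin{proof}
All the ideals $J$ contain a fixed power of $\mm$, so we may discard all large degrees. Giving $J$ is the same as giving a module map $\psi:z_a\to S/f^rJ_a$ whose reduction modulo $f^r$ is multiplication by $\upsilon$; the ideal is the preimage of the image of $\psi$. This correspondence is algebraic in both directions. The conditions on $(\upsilon,\psi)$ are affine-linear equations in a vector bundle on $A$. By hypothesis they are everywhere solvable and of constant rank. Since $A$ is reduced, their solutions form an affine bundle.
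\end{proof}

\subsection{Energy function}
For the rest of this section, $\Gamma$ is not of type $E_8^{(1)}$. The stabilizer of a line is cyclic of order $|\Gamma|/e=\deg g$, so $K^\Gamma=\C[g^{\pm1}]$. For a column $L$, define $|L|_0\in\Z$ by $L^\Gamma=g^{|L|_0}\C[g]$.

Let $\varphi_i(L)$ and $\varepsilon_i(L)$ be the multiplicities of $\rho_i$ in $L/\mm L$ and in the socle of $K/L$. The Koszul complex of $K$ is exact, so these numbers count the generators and the relations in a minimal resolution of $L$. Hence
\[
\wt L=\sum_i\big(\varphi_i(L)-\varepsilon_i(L)\big)\Lambda_i
\]
is a classical weight of level $0$. We have $\wt\OO=\Lambda_0-\Lambda_o$, and $\wt L'=\wt L-\alpha_i$ if $L/L'\cong\rho_i$.

Since $o\ne0$ and $\dim\rho_o=1$, the weight $\Lambda_0-\Lambda_o$ is minuscule. Its Weyl group orbit $B$, with $\tilde f_i\lambda=\lambda-\alpha_i$ whenever $\langle h_i,\lambda\rangle=1$, is the minuscule perfect crystal of level $1$. Its affinization is $B^{\rm aff}=B\times\Z$, where $\tilde f_0$ raises the second coordinate by one.

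\begin{Prop}\label{prop:crystal}
Let $X$ be the set of Young columns. We have $\varepsilon_i+\varphi_i\le1$ on $X$. The map $L\mapsto(\wt L,|L|_0)$ is a bijection $X\to B^{\rm aff}$, under which $\tilde f_iL$ is the column $L'\subset L$ with $L/L'\cong\rho_i$.
\end{Prop}

\begin{proof}
Since $\dim L/\mm L\le\dim L/xL=e$, only finitely many weights occur. Let $X'$ be the set of columns whose weight has maximal length. If we remove from $L$ all its generators of color $i$, the square length of the weight increases by $2\varphi_i(L)\varepsilon_i(L)$. Thus $\varphi_i\varepsilon_i=0$ on $X'$. Removing all generators of color $i$, or adjoining the socle of $K/L$ of color $i$, therefore defines an involution of $X'$ which acts on weights as the simple reflection $s_i$.

Using these involutions for $i\ne0$, in an order depending only on $\wt L$, we can move $L\in X'$ to a column with $\varphi_i=0$ for all $i\neq0$. That column is generated by invariants, so it is $g^{|L|_0}\OO$. Consequently $X'$ maps bijectively to $B\times\Z$, and $\varepsilon_i+\varphi_i\le1$ on $X'$. It follows that $X'$ is stable under adding or removing one composition factor. Any two columns are connected by such steps, so $X'=X$.
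\end{proof}

An \textit{affine energy function} is a function on $X\otimes X$ which is constant on connected components and satisfies
\[
\Haff(g^aL'\otimes g^bL)=\Haff(L'\otimes L)+a-b.
\]
It is unique up to a constant, since $B\otimes B$ is connected. As in \cite{FHKS}, we normalize it to vanish on adjacent columns of the ground-state wall.

\begin{Prop}\label{prop:energy}
We have $\Haff(L'\otimes L)=1-\min\{n\mid g^nL'\subset L\}$.
\end{Prop}

\begin{proof}
The right side vanishes on $t^{k+1}\OO\otimes t^k\OO$, because $t\notin\OO$ by Lemma \ref{lem:dual}, while $gt\in K_{\ge e-1}\subset\OO$. It remains to show that the Kashiwara operators preserve the condition $L'\subset L$.

This is clear when $\tilde f_i$ acts on $L'$ or $\tilde e_i$ acts on $L$. If $\tilde f_i$ acts nontrivially on $L$, then $\varphi_i(L')\le\varepsilon_i(L)=0$. So $L'$ has no quotient $\rho_i$, and $L'\subset\tilde f_iL$. If $\tilde e_i$ acts nontrivially on $L'$, then $\varepsilon_i(L)\le\varphi_i(L')=0$. So $K/L$ has no submodule $\rho_i$, and $\tilde e_iL'\subset L$.
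\end{proof}

Thus the condition $L_{k+1}\not\subset L_k$ reads $\Haff(L_{k+1}\otimes L_k)\le0$. Our walls are therefore the normally ordered sequences $\cdots\otimes L_1\otimes L_0$ that label the basis of the Fock space in \cite{KMPY}; compare \cite{Kang03,Lau}.

\subsection{Reduced Young walls}

\begin{defn}
A Young wall is \textit{reduced} if $\Haff(L_{k+1}\otimes L_k)=0$ for all $k$.
\end{defn}

\begin{Thm}\label{thm:cells}
Assume that $\Gamma$ is not of type $E_8^{(1)}$.
\begin{enumerate}
\item The columns of every punctual ideal form a Young wall. The sets $\LL_Y$ of punctual ideals with given wall $Y$ are nonempty and form affine pavings of the varieties $\LL(v,\Lambda_0)$. Their subsets of graded ideals form affine pavings of the varieties $\HH_0(V)$.
\item If $\LL_Y\subset\LL(v,\Lambda_0)$, then
\[
\dim\LL_Y=\dim\LL(v,\Lambda_0)+\sum_{k\ge0}\Haff(L_{k+1}\otimes L_k).
\]
In particular, the irreducible components of $\LL(v,\Lambda_0)$ are the closures of its cells $\LL_Y$ with $Y$ reduced.
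\end{enumerate}
\end{Thm}

\begin{proof}
For a column $L$, the representation $L/\mm L$ is multiplicity-free, so every submodule between $\mm L$ and $L$ is graded. By induction on the colength, the image in $\OO$ of any punctual ideal is a column. By Proposition \ref{prop:key}, its columns form a wall. By Proposition \ref{prop:crystal}, giving this wall is equivalent to giving the contents of the modules $S/(J+f^kS)$. These are upper semicontinuous, so the partition is filtrable.

Put $Y'=(t^{-1}L_1,t^{-1}L_2,\dots)$, $M=L_0$ and $M'=t^{-1}L_1$. The morphism $\LL_Y\to\LL_{Y'}$, $J\mapsto J'=(J:f)$, has as fiber a torsor under $\Hom_S(M,fS/fJ')^\Gamma$. Let $u$ and $z$ be the contents of $\OO/M$ and $fS/fJ'$, so that $v=u+z$. The minimal resolution of $M$ gives
\[
\dim\Hom_S(M,fS/fJ')^\Gamma-\dim\Ext^1_S(M,fS/fJ')^\Gamma=z_0-z_o-(u,z).
\]
We have $\OO\subset M'M^\perp\subset M^\perp$, and $\dim(M^\perp/\OO)^\Gamma=u_o$ by duality. By Lemma \ref{lem:dual}, $g^{-a}\in M'M^\perp$ if and only if $g^aL_1\not\subset L_0$. Hence $\dim(M'M^\perp/\OO)^\Gamma=-\Haff(L_1\otimes L_0)$. By Proposition \ref{prop:key}(3), the fiber has dimension
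\[
u_o+z_0-z_o-(u,z)+\Haff(L_1\otimes L_0).
\]
This is constant, so $\LL_Y\to\LL_{Y'}$ is an affine bundle by Lemma \ref{lem:bundle}. By induction on the colength, $\LL_Y$ is an affine space. The same argument with \eqref{eq:fiber} applies to graded ideals. This proves (1).

The Lagrangian subvarieties containing $\LL_Y$ and $\LL_{Y'}$ have dimensions $v_0-(v,v)/2$ and $z_o-(z,z)/2$. Since $\wt M$ and $\wt\OO$ have the same length, $(u,u)/2=u_0-u_o$. The difference of the two dimensions is therefore $u_o+z_0-z_o-(u,z)$, and (2) follows by induction.
\end{proof}

\section{Young wall model for $E_8^{(1)}$}\label{sec:E8}

In this section $\Gamma$ is the binary icosahedral group, and all ideals are graded and punctual. Now $f$ and $t$ are invariants of degrees $12$ and $10$. So for a graded submodule $U\subset\tS$,
\begin{equation}\label{eq:shift}
(U\cap f^k\tS)/(U\cap f^{k+1}\tS)\ \text{ is }L_k(U)\text{ with its degrees raised by }2k.
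\end{equation}

\subsection{Young columns}
The Dynkin diagram has a branch node $\star$ and three arms, which we name by their lengths $\beta\in\{1,2,5\}$. Let $\beta_n$ be the node of the arm $\beta$ at distance $n$ from $\star=\beta_0$.

The representation $K_d$ is induced from the $d$-th power of a faithful character of a cyclic group of order $10$. The exponents of this group are $5-n,3-n,\dots,n-5$ at the node $5_n$. They are $\pm3$ at $2_2$, $\pm2,\pm4$ at $2_1$, and $0,\pm4$ at $1_1$. Fix $D\equiv5\pmod{10}$, and measure degrees from $D$. By Frobenius reciprocity, the constituents of $K$ are as follows, with period $10$.
\[
\begin{array}{c|c|c|c|c|c|c}
\text{degree}&0&\pm1&\pm2&\pm3&\pm4&5\\ \hline
\text{nodes}&\star,\star&1_1,2_1,5_1&\star,2_2,5_2&2_1,5_1,5_3&\star,5_2,5_4&1_1,5_1,5_3,5_5
\end{array}
\]
We call the one-dimensional spaces $K_{i,d}$ \textit{blocks}, and put $E=K_{\star,0}\cong\C^2$. The table shows that
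\begin{equation}\label{eq:table}
K_{\beta_n,d}=0\ \ (|d|<n),\qquad \dim K_{\beta_n,\pm(n+2k)}=1+\delta_{k,5}\ \ (k\ge0,\ 1\le n+k\le\beta).
\end{equation}
On the arm $\beta$ we single out the blocks $P_n=K_{\beta_n,n}$ and $Q_n=K_{\beta_n,-n}$, where $1\le n\le\beta$.

\begin{Lem}\label{lem:arrows}
Every arrow between two blocks is nonzero. On each arm, the image $p_\beta$ of $Q_1\to E$ is a line, equal to the kernel of $E\to P_1$. The three lines $p_\beta$ are distinct.
\end{Lem}

\begin{proof}
For $M=K$ the complexes \eqref{eq:koszul} are short exact sequences. Consider
\[
0\to K_{\beta_n,d-1}\to K_{\beta_{n-1},d}\oplus K_{\beta_{n+1},d}\to K_{\beta_n,d+1}\to0,
\]
where $K_{\beta_{n-1},d}$ is a block, and use descending induction on $n\ge1$. If the other middle term is zero or absent, then just one end is nonzero, and its arrow is an isomorphism. Otherwise both ends are blocks. The path through $K_{\beta_{n+1},d}$ is nonzero by induction, hence so is the other path.

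The same sequence for $n=1$, $d=0$ gives the second assertion. The kernel of the map from the sum of the three blocks $Q_1$ to $E$ is the image of $K_{\star,-2}$. All three components of this image are nonzero, which gives the last assertion.
\end{proof}

For $p\in\PP^1=\PP(E)$ and $0\le r,s\le\beta$, define
\[
N_p=p+K_{>0},\qquad C_\beta(r,s)=\big(N_{p_\beta}\text{ with }Q_1,\dots,Q_r\text{ added and }P_1,\dots,P_s\text{ removed}\big).
\]
These are columns, and $C_\beta(r',s')\subset C_\beta(r,s)$ if and only if $r'\le r$ and $s'\ge s$. We say that a column $L$ is \textit{centered} at $D$ if $L\cap E$ is a line.

\begin{Prop}\label{prop:columns}
The columns centered at $D$ are the $N_p$ and the $C_\beta(r,s)$. A column has at most one center, and it is determined by its dimension vector unless it is of the form $N_p$ for some center.
\end{Prop}

\begin{proof}
The block $K_{\star,2}$ receives arrows from all three blocks $P_1$. By the table, every block of degree $3,\dots,6$ other than a $P_n$ receives an arrow from a block other than a $P_n$. Also, $K_6$ generates $K_{\ge6}$. Hence a line $p\subset E$ generates $C_\beta(0,\beta)$ if $p=p_\beta$, and generates $N_p$ otherwise.

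Symmetrically, and since $K$ has zero socle, a nonzero vector at a position of negative degree generates all of $E$, unless it lies in some $Q_n$. In that case it generates $Q_n,\dots,Q_1$ and $p_\beta$. This proves the first assertion, and uniqueness of the center follows. A column without a center contains all or nothing of $K$ at each position.
\end{proof}

If a wall contains the consecutive columns $C_1(1,0),N_p,C_2(0,1)$, then $p$ ranges over $\PP^1\setminus\{p_1,p_2\}\cong\C^*$. So fixing the dimension vectors of the columns does not lead to a paving. We now put one of the missing points back.

\subsection{Pencils}

\begin{defn}
Fix a center, an arm $\beta$ and integers $1\le m\le s_1\le\dots\le s_m\le\beta$. For $p\in\PP^1$, let $\Pi(p)$ be the following sequence of $m+1$ columns, where $C=C_\beta$.
\[
\begin{array}{lllllll}
p\ne p_\beta:&N_p,&C(0,s_1),&C(1,s_2),&\dots,&C(m-1,s_m)&\text{(\textit{general} form)},\\
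p=p_\beta:&C(0,m),&C(1,s_1),&C(2,s_2),&\dots,&C(m,s_m)&\text{(\textit{special} form)}.
\end{array}
\]
A \textit{pencil} in a Young wall is a group of consecutive columns equal to some $\Pi(p)$ and followed by a column that is not contained in $C(m,s_m)$.
\end{defn}

In either form, no column is contained in the preceding one. We put $s_0=m$. Let $\Upsilon=\{1\}$ if $m\le4$, and $\Upsilon=1+\C f^5/g^3$ if $m=5$.

\begin{Prop}\label{prop:pencil}
There is an algebraic family $(z_p)_{p\in\PP^1}$ of graded submodules of $\tS/f^{m+1}\tS$, with constant dimension vector, such that the graded submodules with columns $\Pi(p)$ are exactly the $\upsilon z_p$ with $\upsilon\in\Upsilon$. The pair $(p,\upsilon)$ is a regular function of $\upsilon z_p$.
\end{Prop}

\begin{proof}
\textit{Construction.} By Proposition \ref{prop:key}, there is a graded submodule $z\subset\tS/f^{m+1}\tS$ with columns
\[
K_{\ge0},\ C(1,s_1),\ \dots,\ C(m,s_m).
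\]
Let $Z_n$ be its component at the position $(\beta_n,n)$, for $0\le n\le m$. By \eqref{eq:shift} and \eqref{eq:table}, we have $Z_0\cong E$. For $n\ge1$, the only contributions to $Z_n$ are the block $P_n$ of column $0$ and the block $Q_n$ of column $n$. The latter gives a line $\lambda_n\subset Z_n$, and we put $\lambda_0=p_\beta$.

For the same reasons, $z$ vanishes in degree $-1$ and at the positions $(\beta_{n+1},n-1)$ with $n\le m$. So the only nonzero arrows into the spaces $Z_n$ are the maps $\phi_n:Z_n\to Z_{n+1}$. If we replace the $Z_n$ by subspaces compatible with these maps, we obtain a submodule of $z$.

By Lemma \ref{lem:arrows}, $\phi_n^{-1}(\lambda_{n+1})=\lambda_n$. Suppose that $\phi_n(\lambda_n)=0$ for some $n<m$. Replace $Z_n$ by $\lambda_n$, and the other $Z_l$ by zero. The columns $n$ and $n+1$ of the resulting submodule are $C(n,s_n)\supset C(n,s_{n+1})$, contrary to Proposition \ref{prop:key}. Hence every $\phi_n$ is an isomorphism.

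Define $z_p$ by replacing each $Z_n$ with the line $\phi_{n-1}\cdots\phi_0(p)$. This line equals $\lambda_n$ if and only if $p=p_\beta$, so the columns of $z_p$ are $\Pi(p)$.

\smallskip
\textit{Uniqueness.} Let $L$ be a column of $\Pi(p)$, and let $L'$ be the column $k\ge1$ places later. Put $\kappa(n,d)=\dim(K/L')_{\beta_n,d}$, which is zero for $n>\beta$. We claim that
\begin{equation}\label{eq:claim}
\sum_{i,d}\mu_{i,d}(L)\dim(K/L')_{i,d-2k}=\delta_{k,5}.
\end{equation}
Write $[n,d]$ for the unit vector at $(\beta_n,d)$, understood to be zero for $n>\beta$. The table gives $\mu(N_p)=[0,0]-[0,2]$. Adding and removing one block at a time, we obtain
\[
\mu(C(r,s))=[r,-r]-[r+1,1-r]+[s+1,s+1]-[s,s+2].
\]
If $L$ is the column $N_p$, then the sum in \eqref{eq:claim} is
\[
\kappa(0,-2k)-\kappa(0,2-2k)=(1+\delta_{k,5})-1 .
\]
Otherwise $L=C(r,s)$ and $L'=C(r+k,s')$ with $r+k\le s\le s'$, and the sum is
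\[
\kappa(r,-r-2k)-\kappa(r+1,1-r-2k)+\kappa(s+1,s+1-2k)-\kappa(s,s+2-2k).
\]
By \eqref{eq:table}, this is $1-0+0-1$ for $k=1$, and $(1+\delta_{k,5})-1+0-0$ for $k\ge2$. The claim follows.

Now build a submodule with columns $\Pi(p)$ by Proposition \ref{prop:key}(2), starting from the last column. By \eqref{eq:euler} and \eqref{eq:claim}, every step is unique, except that for $m=5$ the choices for column $0$ form a torsor under a one-dimensional space. Multiplication by $f^5/g^3$ is an element of this space. Up to a nonzero scalar it is the map $L_0\to K/L_5$ given by $t^{-1}$. It is nonzero, since $t^{-1}L_0$ has a component of degree $-10$ and $L_5\subset K_{\ge-5}$. So the choices are exactly the $\upsilon z_p$.

Finally, for $\upsilon=1+cf^5/g^3$, the component of $\upsilon z_p$ at $(\star,0)$ is spanned by $a+c(f^5/g^3)a$, where $a\in Z_0$ spans $p$. Both $p$ and $c$ are regular functions of this line.
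\end{proof}

\subsection{Types of Young walls}
Let $C(0,s_1)$, with $s_1\ge1$, be a column of a wall. Its \textit{run} is the longest sequence of consecutive columns
\[
C(0,s_1),\ C(1,s_2),\ \dots,\ C(n-1,s_n),\qquad s_1\le\dots\le s_n,
\]
that starts at this column and keeps the same center and arm.

\begin{Lem}\label{lem:parse}
Distinct pencils in a wall are disjoint. If a column $N_p$ is followed by a column $C(0,s_1)$ with the same center and $s_1\ge1$, then the latter lies in a pencil.
\end{Lem}

\begin{proof}
By Proposition \ref{prop:columns}, for $m\geq1$,
\begin{equation}\label{eq:cap}
L\subset C(m,s)\ \text{ and }\ L\not\subset C(m-1,s)\quad\Longleftrightarrow\quad L=C(m,s')\text{ with }s'\ge s.
\end{equation}
Each pencil contains exactly one column of the form $C(0,s)$ with $s\ge1$. Take such a column, and let $n$ be the length of its run. If $n>s$, it lies in exactly one pencil, namely the special one formed by the first $s+1$ columns of the run. If $n\le s$, then by \eqref{eq:cap} it lies in a pencil exactly when it is preceded by some $N_p$ with the same center. That pencil is the general one formed by $N_p$ and the whole run. Different runs are disjoint and contain no $N_p$, so both assertions follow.
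\end{proof}

We cut a wall into \textit{segments}, which are its pencils and the remaining single columns. Each pencil and each single column $N_p$ carries a parameter $p\in\PP^1$. The \textit{type} of the wall is its sequence of segments with these parameters forgotten. In particular, the type does not record whether a pencil is general or special.

\begin{Lem}\label{lem:param}
The parameters $(q_1,\dots,q_N)$ of the walls of a given type $\tau$ form an open subset $Y_\tau\subset(\PP^1)^N$. It is defined by at most one condition for each $l$, either $q_l\ne q_{l-1}$ or $q_l\ne\mathrm{constant}$. In particular, $Y_\tau$ has an affine paving.
\end{Lem}

\begin{proof}
Define the \textit{cap} of a pencil to be $C(m,s_m)$, and the cap of a single column to be the column itself. In a wall, the first column $F$ of a segment is never contained in the cap $L$ of the preceding segment.

Conversely, parameters satisfying these conditions give a wall in which the prescribed groups are pencils. Any further pencil would consist of single columns of $\tau$. It cannot be general, by Lemma \ref{lem:parse} applied to a wall of type $\tau$. It cannot be special either, since it would then involve no parameter and would occur in every wall of type $\tau$. Thus the conditions $F\not\subset L$ define $Y_\tau$. Those that do not depend on the parameters hold automatically.

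Suppose that the segment of $F$ has a parameter $q_l$, and measure degrees from its center. Then $F\cap E=q_l$ and $F\subset N_{q_l}$. If $L$ does not have this center, then $F\subset L$ if and only if $E\subset L$, independently of the parameters. If $L=N_{q_{l-1}}$ with this center, the condition is $q_l\ne q_{l-1}$. If $L$ is a fixed column with this center, at most the value $q_l=L\cap E$ is excluded.

Suppose that $F$ has no parameter and $L=N_p$. If $F$ does not have the center of $L$, then $F\subset L$ if and only if $F\cap E=0$. Otherwise $F=C(r,s)$ with $r\ge1$ by Lemma \ref{lem:parse}, and $F\not\subset L$. In neither case is there a condition on $p$.

To pave $Y_\tau$, restrict each unconstrained $q_l$ to a chosen point or to its complement. Each resulting set is a tower of affine line bundles over a point.
\end{proof}

Let $\HH_\tau$ be the set of graded ideals whose wall has type $\tau$. It lies in a single $\HH_0(V)$. Since we have merged strata, filtrability needs a proof.

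\begin{Prop}\label{prop:filtrable}
The sets $\HH_\tau$ contained in $\HH_0(V)$ form a filtrable partition.
\end{Prop}

\begin{proof}
Define the \textit{shape} of $J\in\HH_0(V)$ to be the array $\sigma_{k,a}=\dim(J\cap f^kS)_a$, where $k\ge0$ and $a$ is a position. It records the dimension vectors of the columns, so it determines the runs and the type. There are finitely many shapes, and their entries are upper semicontinuous functions of $J$.

A \textit{reset} $(k,\beta,m)$ changes a special pencil on the arm $\beta$ in the columns $k,\dots,k+m$ to its general form. Since $Y_\tau$ is open, this takes a shape to a shape. Draw an edge $\sigma\to\sigma'$ if $\sigma\le\sigma'$ entrywise, or if $\sigma'$ is a reset of $\sigma$. Any two shapes of the same type are joined by a directed path: reset all special pencils and then increase. It therefore suffices to show that all shapes on a directed cycle have the same type. Fix such a cycle.

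\smallskip
\textit{Step 1.} For $1\le n\le m$, a reset $(k,\beta,m)$ inserts $P_n$ in column $k$ and deletes $Q_n$ from column $k+n$. If this reset occurs in the cycle, we call these two blocks \textit{partners}. They lie at the same position $a$ of $S$, and the entries lowered by the reset are the $\sigma_{l,a}$ with $k<l\le k+n$.

An entry that is never lowered is constant on the cycle. This applies at the node $\star$, so the centers of the columns are constant. The intervals $[k,k+n]$ of two different pairs of partners at $a$ are disjoint, because otherwise they would have a common center, and $a$ and the center determine $k$. By \eqref{eq:table}, the columns strictly between $k$ and $k+n$ contribute nothing at $a$. We conclude:
\begin{itemize}
\item[$(*)$] Along the cycle only partners can appear or disappear, and exactly one of two partners is present in each shape.
\end{itemize}

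\textit{Step 2.} Choose a reset $(k,\beta,m)$ of the cycle with $k$ maximal, and then $m$ maximal. Let $s_1,\dots,s_m$ be its integers. No block $P$ in a column after $k$ varies, so column $k+n$ always has the form $C_\beta(\,\cdot\,,s_n)$ for $1\le n\le m$. Hence every reset starting at $k$ is on the arm $\beta$. The only blocks $P$ that can be missing from column $k$ are thus $P_1,\dots,P_m$ on this arm.

Suppose that the cycle contains a reset $(k',\beta',m')$ with $k'<k\le k'+m'$, and consider the shape just before it. Column $k$ is then $C_{\beta'}(k-k',s)$ with $s\ge m'$. So $\beta'=\beta$ and $m'\le s\le m$. Put $l=k'+m'+1$, so that $k<l\le k+m$. Since $s\le m\le s_1\le\dots\le s_m$, the columns $l-1$ and $l$ are $C(m',s')$ and $C(r,s'')$ with $s'\le s''$. The wall condition forces $r>m'$.

So $Q_{m'+1}$ is present in column $l$. Its only possible partner is the block $P_{m'+1}$ of column $k'$, which is present as well, since that column is $C(0,m')$. By $(*)$, $Q_{m'+1}$ is always present in column $l$. But just before the reset $(k,\beta,m)$, column $l$ is $C(l-k,s_{l-k})$ with $l-k\le m'$. This is a contradiction.

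\smallskip
\textit{Step 3.} By Step 2 and $(*)$, in each shape of the cycle the columns $k,\dots,k+m$ are
\[
C(0,r),\ C(1,s_1),\ \dots,\ C(r,s_r),\ C(r,s_{r+1}),\ \dots,\ C(m-1,s_m)
\]
for some $0\le r\le m$, where $r=0$ stands for the general form and $r=m$ for the special form. For $0<r<m$ the wall condition fails, since $C(r,s_{r+1})\subset C(r,s_r)$. All resets not starting at $k$ end before column $k$, so we can repeat Steps 2 and 3 with them.

Thus the shapes of the cycle differ only by switching some disjoint groups of columns between general and special form. The column after such a group is either constant or the first column of another group. It is not of the form $C(m,s')$ with $s'\ge s_m$ when the group is special, hence it never is. By \eqref{eq:cap}, the group is a pencil in every shape of the cycle. Any other pencil in one of these shapes is disjoint from the groups, and it persists for the same reason. So the type is constant on the cycle.
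\end{proof}

\begin{Thm}\label{thm:E8}
In type $E_8^{(1)}$, the map $\HH_\tau\to Y_\tau$ is a composition of affine bundles, and every $\HH_0(V)$ has an affine paving.
\end{Thm}

\begin{proof}
We use induction on the colength. Suppose that the first segment of $\tau$ has $r$ columns. Let $\tau'$ be the type obtained by deleting it and multiplying the other columns by $t^{-r}$. Taking $J'=(J:f^r)$, together with the first parameter if this segment has one, defines a morphism
\[
\HH_\tau\longrightarrow A=Y_\tau\times_{Y_{\tau'}}\HH_{\tau'} .
\]
It is surjective by Proposition \ref{prop:key}, and it suffices to show that it is an affine bundle. For a single column this follows from \eqref{eq:fiber} and Lemma \ref{lem:bundle}.

For a pencil, $r=m+1$, and Proposition \ref{prop:pencil} identifies $\HH_\tau$ with the variety $Z$ of Lemma \ref{lem:bundle}. The fiber over $(p,J')$ is built by $r$ applications of Proposition \ref{prop:key}(2). By \eqref{eq:claim} and the additivity of $\chi$, its dimension is
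\[
\delta_{m,5}+\chi(z_p,f^r\tS/f^rJ')=\delta_{m,5}+\chi(z_p,f^r\tS)-\chi(z_p,f^rJ').
\]
The term $\chi(z_p,f^r\tS)$ depends only on the localization $z_p[g^{-1}]=\tS/f^r\tS$. The last term depends only on dimension vectors. So the dimension is constant, and Lemma \ref{lem:bundle} applies.

The second assertion follows from Lemma \ref{lem:param} and Proposition \ref{prop:filtrable}.
\end{proof}

\begin{Ex}
Take the center $D=15$, so that $t\OO=C_5(5,5)$, and put $L_k=t^k\OO$ for $k\ge1$. For $L_0$ we may take any $N_p$, or any of the seven columns $C_\beta(r,r)\ne t\OO$ with $r\ge1$. In each case $S/J$ is the regular representation. We recover the $\C^*$-fixed locus on the minimal resolution of $\C^2/\Gamma$, which consists of a projective line and seven points.
\end{Ex}

\section{Young wall construction of affine pavings}\label{sec:main}

\begin{Thm}\label{thm:hilb}
For every $\Gamma$ and every $v$, the Hilbert scheme $\MM(v,\Lambda_0)$, the punctual Hilbert scheme $\LL(v,\Lambda_0)$ and the variety $\MM(v,\Lambda_0)^{\C^*}$ of graded ideals have affine pavings.
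\end{Thm}

\begin{proof}
The last variety is paved by Theorems \ref{thm:cells} and \ref{thm:E8}. Now apply Proposition \ref{prop:BB}.
\end{proof}

To pass to finite type, we look at the ideals contained in an ideal of extremal weight.

\begin{Prop}\label{prop:embed}
Let $i\ne0$, and let $V$ be a dimension vector that vanishes at the node $0$. Then $\HH_i(V)$ is isomorphic to a union of connected components of some $\HH_0(V')$.
\end{Prop}

\begin{proof}
Let $\varpi_j$ denote the fundamental weights of the finite root system, with $\varpi_0=0$. Choose a node $b$ with $\dim\rho_b=1$ such that $\varpi_i-\varpi_b$ lies in the root lattice. Translating $\Lambda_b$ by this element gives an extremal weight $\lambda=\Lambda_b-\sum v^0_j\alpha_j$ with $\langle h_j,\lambda\rangle=\delta_{i,j}$ for all $j\ne0$. By Theorem \ref{thm:nak}, $\MM(v^0,\Lambda_b)$ is nonempty of dimension zero. It yields a graded submodule $J^0\subset S\otimes\rho_b$. Let $V^0$ be the dimension vector of the quotient, and let $W$ be that of $\rho_b$ in degree $0$. Then $\Delta(V^0,W)=0$.

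For $j\ne0$, the variety obtained by lowering $v_j^0$ by one would have dimension $-2-2\delta_{i,j}$, so it is empty. Hence the socle of $(S\otimes\rho_b)/J^0$ is $\Gamma$-invariant. In the minimal resolution $0\to F_1\to F_0\to J^0\to0$, the module $F_1$ is therefore generated by invariants. For $j\ne0$, the multiplicity of $\rho_j$ among the generators of $F_0$ is then $\sum_d\mu_{j,d}(J^0)=\langle h_j,\lambda\rangle=\delta_{i,j}$. Let $n$ be the degree of the generator $\rho_i$.

It follows that the graded quotients of $J^0$ without invariants are exactly those of $S\otimes\rho_i$, with degrees raised by $n$. Writing $V[n]$ for the shifted dimension vector, we obtain a closed embedding
\[
\HH_i(V)\hookrightarrow\HH_b(V^0+V[n]).
\]
We have $\mu(J^0)=W-\mu(V^0)$, and expanding the formula in Theorem \ref{thm:nak}(4) gives
\[
\Delta(V^0+V[n],W)=\Delta(V^0,W)+\Delta\big(V[n],\mu(J^0)\big).
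\]
The last term involves $\mu(J^0)$ only at the nodes $j\ne0$, where it is the unit vector at $(i,n)$. So the two smooth varieties have the same pure dimension, and the embedding is open. Finally, tensoring with $\rho_b^{-1}$ identifies the target with some $\HH_0(V')$.
\end{proof}

\begin{Thm}\label{thm:quiver}
Let $\MM(v,w)$ be any quiver variety of finite type $ADE$, or a quiver variety of affine type $ADE$ with $w$ supported on the nodes $i$ such that $\dim\rho_i=1$. For every closed subgroup $A\subset T$, the varieties $\MM(v,w)^A$ and $\LL(v,w)^A$ have affine pavings. In particular, this holds for $\MM(v,w)$ and $\LL(v,w)$ themselves, and for all graded and cyclic quiver varieties of finite type.
\end{Thm}

\begin{proof}
Choose a generic cocharacter of $T=T_w\times\C^*$ whose second component is sufficiently large compared with the first. It contracts $\MM_0(v,w)$ to $0$, and its fixed locus is the projective variety $\MM(v,w)^T$. Since $\pi$ is projective, Proposition \ref{prop:BB} applies to the smooth variety $\MM(v,w)^A$, in which the points with a limit at infinity form $\LL(v,w)^A$. It remains to pave $\MM(v,w)^T$.

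By Theorem \ref{thm:nak}, this is a disjoint union of products of varieties $\HH_i(V)$ with $w_i>0$. Each factor is a union of connected components of some $\HH_0(V')$. In finite type this is Proposition \ref{prop:embed}, and for $\dim\rho_i=1$ it follows by tensoring with $\rho_i^{-1}$. Affine pavings pass to unions of connected components and to products, so Theorem \ref{thm:hilb} completes the proof.
\end{proof}

\begin{Rmk}
Two questions are not settled here. Theorem \ref{thm:quiver} does not cover affine framings at nodes with $\dim\rho_i>1$. Also, our cells in type $E_8^{(1)}$ are labeled by the types $\tau$ together with the cells of $Y_\tau$, and we have not matched these labels with the walls of \cite{Lau}.
\end{Rmk}

\end{document}
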